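\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Shapes, fingerprints and the Weil--Petersson distance}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Sharon and Mumford proposed to compare two planar shapes by the Weil--Petersson distance between their fingerprints, a quantity defined by minimizing over paths. We determine this distance up to absolute multiplicative constants. Its square is comparable to the Loewner energy of the relative fingerprint, and also to an elementary integral of the Beurling--Ahlfors ratios of that map and its inverse. The squared distance from a shape to the circle is comparable to an explicit double integral over the shape. The constants do not depend on smoothness or on quasiconformal distortion.
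\end{abstract}

\maketitle

\section{Introduction : distances between shapes}

Let $\Gamma$ be a \textit{shape}, that is, a smooth Jordan curve in $\C$. Map the unit disk conformally onto the inside of $\Gamma$ by $\phi_-$, and map the exterior of the disk onto the outside by $\phi_+$, with $\phi_+(\infty)=\infty$ and $\phi_+'(\infty)>0$. The circle diffeomorphism $k=\phi_+^{-1}\circ\phi_-$ is the \textit{fingerprint} of $\Gamma$. By a theorem of Kirillov \cite{KIR}, fingerprints identify shapes, up to translation and scaling, with orientation preserving diffeomorphisms of the circle, up to precomposition with M\"obius maps. They can be very explicit. Ebenfelt, Khavinson and Shapiro \cite{EKS} showed that polynomial lemniscates correspond to roots of Blaschke products, and Younsi \cite{YOU} showed that rational lemniscates correspond to solutions of $A\circ k=B$, with $A$ and $B$ Blaschke products.

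Sharon and Mumford \cite{SHM} used this identification to measure how much two shapes differ. Given a path of fingerprints $k_s$, form the vector field $v_s=(\partial_sk_s^{-1})\circ k_s$ on the circle, and define the speed of the path by
$$\Big(\sum_{n\ge2}(n^3-n)\,|\widehat{v_s}(n)|^2\Big)^{1/2}.$$
This is the \textit{Weil--Petersson metric}. We write $d$ for the resulting distance, taken in the Hilbert manifold of Takhtajan and Teo \cite{TT}. Any two shapes are joined by a unique geodesic \cite{GBR}, and in practice $d$ is found by computing that geodesic numerically \cite{SHM,FN}. One would like instead to read the distance from the shapes or from their fingerprints.

It is well understood when a Jordan curve lies at \textit{finite} distance from the circle. There are characterizations by conformal maps \cite{CUI,TT}, by the fingerprint \cite{SHE,WHS}, by the Loewner energy $I$ \cite{WAN}, and by many geometric quantities \cite{BIS}. See \cite{WAN2} for a survey, and \cite{FVW} for the energy as a function of the fingerprint. Much less is known about the \textit{size} of the distance. The best general upper bound of which we are aware is due to Bridgeman, Bromberg, Vargas Pallete and Wang \cite{BBVW}. They identified $I$ with a renormalized volume and used its gradient flow to prove an estimate of the form $d\le C(I+1)$. This is in line with Brock's theorem for closed surfaces \cite{BRO}, where distance and volume are linearly related. In the other direction, the first variation of $I$ gives only $d\ge c\sqrt I$.

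Our aim is to close this gap and to give formulas for $d$. We write $X\lesssim Y$ if $X\le CY$ for an \textit{absolute} constant $C$, and $X\asymp Y$ if also $Y\lesssim X$. Let $\Gamma_1,\Gamma_2$ have fingerprints $k_1,k_2$, and use M\"obius changes of variable to regard $h=k_1^{-1}\circ k_2$ as an increasing homeomorphism of $\R$. Set
\begin{equation}\label{defB}
\B(h):=\int_0^\infty\!\!\int_\R\left(\frac{h(x+t)-2h(x)+h(x-t)}{h(x+t)-h(x-t)}\right)^2\frac{dx\,dt}{t^2}.
\end{equation}
We prove that
\begin{equation}\label{main}
d(\Gamma_1,\Gamma_2)^2\;\asymp\;I(h)\;\asymp\;\B(h)+\B(h^{-1}).
\end{equation}
So the correct exponent is $1/2$, at all distances. The last expression involves neither a path nor a welding problem. For rational lemniscates, for instance, it is computed from the Blaschke products alone. We also prove that, with $n$ the outer unit normal,
\begin{equation}\label{geom}
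d(\Gamma,\text{circle})^2\;\asymp\;\frac1{\pi^2}\int_\Gamma\int_\Gamma\frac{\langle x-y,n(x)\rangle\,\langle y-x,n(y)\rangle}{|x-y|^4}\,|dx|\,|dy|-1 .
\end{equation}
The constants come from compactness arguments and are not explicit.

The idea of bounding distance by descending the gradient of the energy comes from \cite{BBB,BBVW}, where one side of the curve is deformed. Here we deform both sides. The key point is that one of the two gradients always has size at least $c\sqrt I$, although either one of them can be much smaller. Section \ref{secen} deduces the first half of \eqref{main} from this inequality, which is proved in section \ref{secsq}. Section \ref{secfin} contains the second half of \eqref{main}, and section \ref{secgeo} contains \eqref{geom}.

\section{Loewner Energy}\label{secen}

Let $\W$ be the group of absolutely continuous, orientation preserving circle homeomorphisms $h$ with $\log|h'|\in H^{1/2}$. By \cite{SHE}, this is the Weil--Petersson class of \cite{CUI,TT}. Let $T_0$ be the space of classes $[h]$ modulo postcomposition with M\"obius maps. The shape with fingerprint $k$ is the point $[k^{-1}]$. From now on we identify the circle with $\R\cup\{\infty\}$, and we call $h$ \textit{normalized} if it fixes $0,1,\infty$.

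Elements of $\W$ are quasisymmetric. So if $h\in\W$ fixes $\infty$, then $h=g^{-1}\circ f$ on $\R$, where $f:\HH^-\to\Omega^-$ and $g:\HH^+\to\Omega^+$ fix $\infty$ and map the two half-planes conformally onto the two sides of a Jordan curve $\Gamma$ through $\infty$. Write $z=x+iy$ and
$$P_f:=\frac{f''}{f'},\qquad S_f:=P_f'-\tfrac12P_f^2,\qquad \|S_f\|^2:=\int_{\HH^-}|S_f|^2y^2\,dA,$$
and similarly for $g$. The \textit{Loewner energy} is
$$I(h):=\frac1\pi\int_{\HH^-}|P_f|^2\,dA+\frac1\pi\int_{\HH^+}|P_g|^2\,dA .$$
By \cite{WAN}, $\pi I$ is the universal Liouville action of \cite{TT}. It is finite, and it is unchanged when $h$ is composed with M\"obius maps on either side; this defines it on all of $\W$. Replacing $h$ by $h^{-1}$ reflects $\Gamma$ and exchanges the roles of $f$ and $g$. Thus $I(h^{-1})=I(h)$. Also, $I(h)=0$ only if $h$ is M\"obius.

We use the following known facts. They are in \cite{TT}; see also \cite{CUI,GBR} for completeness, \cite{NV,GBR} for (2), and \cite{BBVW} for (3).

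\begin{proposition}\label{known}
\begin{enumerate}
\item $T_0$ is a connected Riemannian Hilbert manifold, complete for $d$, on which $\W$ acts isometrically by precomposition. Smooth diffeomorphisms are dense, and inversion of normalized maps is continuous.
\item Along a $C^1$ path of normalized maps one has $\partial_sh_s=v_s\circ h_s$, with $v_s$ locally absolutely continuous. The squared speed is a fixed multiple of
$$\int_\R\int_\R\frac{|v_s'(a)-v_s'(b)|^2}{(a-b)^2}\,da\,db .$$
\item $I$ is real-analytic on $T_0$, and its gradient at $[h]$ has norm $c_0\|S_g\|$, for a fixed $c_0>0$.
\end{enumerate}
\end{proposition}

In particular, the gradient of $I$ at $[h^{-1}]$ has norm $c_0\|S_f\|$. Our first result is the following.

\begin{theorem}\label{thmdist}
For all $h_1,h_2\in\W$,
$$d([h_1],[h_2])^2\asymp I(h_1\circ h_2^{-1}).$$
\end{theorem}

One direction is elementary and surely known to experts. By the Paley--Wiener theorem, a square integrable holomorphic function $P$ on a half-plane satisfies
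\begin{equation}\label{hardy}
\int|P|^2\,dA=2\int|P'|^2y^2\,dA .
\end{equation}
The Koebe distortion theorem gives $|yP_f|\le3$ and $|yP_g|\le 3$. Hence
$$\|S_g\|^2\le2\int|P_g'|^2y^2\,dA+\frac12\int|P_g|^4y^2\,dA\lesssim I(h).$$
By Proposition \ref{known}(3), the function $\sqrt I$ is therefore Lipschitz on $T_0$, with an absolute constant. Since $d([h_1],[h_2])=d([h_1\circ h_2^{-1}],[\id])$, we obtain $I(h_1\circ h_2^{-1})\lesssim d([h_1],[h_2])^2$.

The other direction rests on the next inequality, whose proof occupies section \ref{secsq}.

\begin{theorem}\label{thmPL}
If $h\in\W$ fixes $\infty$, then $I(h)\lesssim\|S_f\|^2+\|S_g\|^2$.
\end{theorem}

\begin{proof}[End of the proof of Theorem \ref{thmdist}]
Give $T_0\times T_0$ the complete metric $d_2$ obtained by adding the distances in the two factors, and define
$$E([h_1],[h_2]):=I(h_1\circ h_2^{-1})^{1/2}.$$
This function is well defined and symmetric, and it vanishes exactly on the diagonal. It is Lipschitz in each variable, hence continuous. Off the diagonal, take $h_1,h_2$ normalized and put $h=h_1\circ h_2^{-1}$. By Proposition \ref{known}, the two partial gradients of $E$ have norms
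$$\frac{c_0\|S_g\|}{2\sqrt{I(h)}}\qquad\text{and}\qquad\frac{c_0\|S_f\|}{2\sqrt{I(h)}}.$$
By Theorem \ref{thmPL}, at least one of these exceeds an absolute constant $c_1>0$.

Fix $Z_0=(X_0,Y_0)$. Ekeland's variational principle \cite{EKE} provides a point $Z=(X,Y)$ such that
$$E(Z)+c_1d_2(Z,Z_0)\le E(Z_0),\qquad E(Z')\ge E(Z)-c_1d_2(Z',Z)\quad\text{for all }Z'.$$
If $X\ne Y$, the second property bounds both partial gradients at $Z$ by $c_1$, which is impossible. So $X=Y$, and the first property gives
$$d(X_0,Y_0)\le d(X_0,X)+d(Y,Y_0)\le E(Z_0)/c_1.\qedhere$$
\end{proof}

The triangle inequality now yields a composition law for the energy. The constant depends neither on the maps nor on their number.

\begin{corollary}
For $h_1,\dots,h_n\in\W$, we have $I(h_1\circ\dots\circ h_n)^{1/2}\lesssim\sum_{j}I(h_j)^{1/2}$.
\end{corollary}

\section{Flat and Rough Squares}\label{secsq}

Let $\Gamma$ be a Jordan curve through $\infty$. Put $\psi=f^{-1}$ on $\Omega^-$ and $\psi=g^{-1}$ on $\Omega^+$. On $\C\setminus\Gamma$, define
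$$\delta(w):=\dist(w,\Gamma),\qquad p:=\delta\,|P_\psi|,\qquad s:=\delta^2|S_\psi|,\qquad dm:=\delta^{-2}dA .$$
The objects $p$, $s$ and $m$ depend only on $\Gamma$ and are invariant under similarities. Koebe's theorem gives $\frac12|yf'(z)|\le\delta(f(z))\le2|yf'(z)|$, and the same holds for $g$. Suppose that $\Gamma$ comes from $h\in\W$, and write $\Sigma:=\|S_f\|^2+\|S_g\|^2$. Changing variables, we get
\begin{equation}\label{ps}
p\le6,\qquad\int p^2\,dm=\pi I(h),\qquad\int s^2\,dm\le4\Sigma .
\end{equation}
Since $P_f'=S_f+\frac12P_f^2$, identity \eqref{hardy} gives $\int|P_f|^2\,dA\le4\|S_f\|^2+\int|P_f|^4y^2\,dA$. Adding the same inequality for $g$, we find
$$\int p^2\,dm\le4\Sigma+4\int p^4\,dm .$$
The part of the last integral where $p\le1/4$ can be absorbed on the left, so that
\begin{equation}\label{reduce}
I(h)\lesssim\Sigma+m(\{p>1/4\}).
\end{equation}

We bound the last term by counting squares. For a closed dyadic square $Q$, let $r_Q$ be its side length, and let $D_t(Q)$ be the open disk with the same center and radius $tr_Q$. Call $Q$ \textit{active} if $\Gamma$ meets $D_1(Q)$. Given $0<\varepsilon<1/10$, call an active square \textit{$\varepsilon$-flat} if both of the following hold.
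\begin{enumerate}
\item[(i)] There is a line $\ell$ such that the points of $D_{1/\varepsilon}(Q)$ at distance more than $\varepsilon r_Q$ from $\ell$ belong to $\Omega^+$ on one side of $\ell$, and to $\Omega^-$ on the other.
\item[(ii)] The set $\Gamma\cap D_2(Q)$ lies in a single component of $\Gamma\cap D_4(Q)$.
\end{enumerate}
The line in (i) passes within $(1+\varepsilon)r_Q$ of the center of $Q$.

\begin{lemma}\label{lemflat}
There is an absolute $\varepsilon\in(0,1/10)$ such that $p(w)\le1/4$ whenever $w$ lies in an $\varepsilon$-flat square $Q$ and $r_Q/16\le\delta(w)\le r_Q/8$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\Gamma_n,w_n$ with $\varepsilon_n\to0$. Rescale so that $Q$ has center $0$ and side $1$. Along a subsequence, $w_n\to w$ and the lines converge to a line $\ell$, with $1/16\le\dist(w,\ell)\le1/8$. Let $U$ be the side of $\ell$ containing $w$. Let $f_n$ map $\HH^+$ conformally onto the side of $\Gamma_n$ containing $w_n$, with $f_n(i)=w_n$ and $f_n(\infty)=\infty$. By the Carath\'eodory kernel theorem, a subsequence converges locally uniformly to a M\"obius map $f_\infty$ of $\HH^+$ onto $U$. Put $a=f_\infty(\infty)$, which may be infinite.

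We claim that $|a|\ge2$. Fix $c\notin\overline U$. For large $n$ the functions $1/(f_n-c)$ are univalent and uniformly bounded, so their Dirichlet integrals are bounded. After transfer to the disk, their boundary values therefore converge in $L^2$. Thus $f_n\to f_\infty$ almost everywhere on $\R$, along a subsequence.

Suppose that $|a|<2$. Then $f_\infty$ has a real pole, and we can choose points of convergence $t_1<t_2<t_3$ with
$$|f_\infty(t_1)|<2,\qquad4<|f_\infty(t_2)|<\infty,\qquad|f_\infty(t_3)|<2 .$$
The only arc of $\Gamma_n\cap\C$ joining $f_n(t_1)$ to $f_n(t_3)$ passes through $f_n(t_2)$. This contradicts (ii) for large $n$, and the claim follows.

The pole of $f_\infty^{-1}$ is $a$, so
$$p(w_n)\to\frac{2\dist(w,\ell)}{|w-a|}\le\frac{1/4}{2-1/\sqrt2}<\frac14,$$
a contradiction.
\end{proof}

Fix this $\varepsilon$. Call a square \textit{rough} if it is active but not $\varepsilon$-flat, and let $N$ be the number of rough squares. Every $w\notin\Gamma$ lies in a dyadic square $Q$ with $r_Q/16\le\delta(w)\le r_Q/8$, and such a square is active. Hence Lemma \ref{lemflat} gives
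\begin{equation}\label{count}
m(\{p>1/4\})\le256\,N .
\end{equation}

The next lemma says that a rough square is either detected by the Schwarzian derivative, or else gives rise to many smaller rough squares. For $\tau>0$, let
$$V_\tau(Q):=\{w\in D_{1/\tau}(Q):\ \delta(w)\ge\tau r_Q\}.$$

\begin{lemma}\label{lembranch}
There is an absolute $\tau>0$ such that every rough square $Q$ satisfies at least one of the following:
\begin{enumerate}
\item[(a)] $\int_{V_\tau(Q)}s^2\,dm\ge\tau$;
\item[(b)] the rough squares $Q'\subset D_5(Q)$ with $r_{Q'}\le r_Q$ satisfy $\sum r_{Q'}\ge400\,r_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there are curves $\Gamma_n$, with sides $\Omega_n^\pm$, for which $Q=[0,1]^2$ is rough, (a) fails with $\tau=1/n$, and (b) fails. Write $D_t=D_t(Q)$. By a diagonal argument we may assume the following. The curves $\Gamma_n$ converge, in the Hausdorff metric of the sphere, to a continuum $X$. Each dyadic square is eventually inactive, eventually rough, or eventually flat. In the last case the lines in (i), with their sides labelled, converge.

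The continuum $X$ contains $\infty$ and meets $\overline{D_1}$. The eventually rough squares in $D_5$ of side at most $1$ have total side length at most $400$. So the set $Y$ of points that lie in infinitely many of them has length zero.

\smallskip
\textit{Step 1: every component $U$ of $\C\setminus X$ is a disk or a half-plane.}
Fix $w\in U$. The sides of $\Gamma_n$ containing $w$ converge to $U$ in the sense of kernels. Hence their normalized conformal maps onto a half-plane converge, along a subsequence, to a conformal map of $U$ onto a half-plane. Each compact subset of $U$ lies in $V_{1/n}(Q)$ for large $n$. Since (a) fails, the limit map has zero Schwarzian derivative, so it is M\"obius.

\smallskip
\textit{Step 2: $X$ is a line, and (i) holds for $Q$ when $n$ is large.}
Let $x\in(X\cap D_4)\setminus Y$, and let $Q_j$ be nested dyadic squares of side $2^{-j}$ containing $x$. Each $Q_j$ is eventually active, and for $j\ge j_0$ it is eventually flat. Let $H_j^\pm$ be the two parts of $D_{1/\varepsilon}(Q_j)$ at distance more than $\varepsilon2^{-j}$ from the limit line. These are convex open sets whose compact subsets lie in $\Omega_n^\pm$ for large $n$. In particular they miss $X$.

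The set $H_{j+1}^+$ is contained in $D_{1/\varepsilon}(Q_j)$ and contains a disk of radius $2^{-j}$. It therefore meets $H_j^+\cup H_j^-$. It cannot meet $H_j^-$, so it meets $H_j^+$. Thus all the $H_j^+$ with $j\ge j_0$ lie in one component $U^+$ of $\C\setminus X$, and $x\in\partial U^+$. In the same way we obtain a component $U^-$ with $x\in\partial U^-$. Compact subsets of $U^\pm$ eventually lie in $\Omega^\pm_n$, so $U^+\ne U^-$.

The set $X\cap D_4$ has positive length, so there are uncountably many such points $x$. There are only countably many pairs of components. Hence some pair $U^+,U^-$ has two common boundary points. By Step 1, these two components are complementary round disks of the sphere. Neither contains $\infty$, so they are the two sides of a line, and $X$ is this line together with $\infty$. Condition (i) for $Q$ follows.

\smallskip
\textit{Step 3: (ii) holds for $Q$ when $n$ is large.}
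If not, then for infinitely many $n$ two components of $\Gamma_n\cap D_4$ meet $D_2$. Each of them is an arc with both ends on $\partial D_4$. So if $\mathcal A=D_4\setminus\overline{D_2}$, at least four components of $\Gamma_n\cap\mathcal A$ join the two boundary circles of $\mathcal A$. The line $X$ meets $\mathcal A$ in two segments. Along a subsequence, two of these four components therefore converge to the closure of the same segment $\sigma$.

Let $x\in\sigma$, and let $Q'$ be a dyadic square containing $x$, so small that $D_4(Q')\subset\mathcal A$. For large $n$ in the subsequence, both components meet $D_1(Q')$. Then $Q'$ is active and violates (ii). So $Q'$ is eventually rough, and $\sigma\subset Y$. This is impossible, because $Y$ has length zero.

\smallskip
Steps 2 and 3 show that $Q$ is flat for large $n$, a contradiction.
\end{proof}

The count that follows is a discrete form of the linear isoperimetric inequality in hyperbolic $3$-space, with squares playing the role of points.

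\begin{proof}[Proof of Theorem \ref{thmPL}]
By Proposition \ref{known}(1) and (3), both sides of the inequality depend continuously on the normalized map $h$. So we may assume that $h$ is a smooth circle diffeomorphism. Then $\Gamma$ is a smooth curve on the sphere \cite{KIR}.

In this case $N$ is finite. Indeed, the arclength parametrization of $\Gamma\cap\C$ is bi-Lipschitz, and its derivative is uniformly continuous with the same limit at both ends. Take any sequence of distinct active squares and rescale them to unit size. A subsequence of the rescaled parametrizations converges locally uniformly to that of a line, and the corresponding squares are eventually flat.

Let $N_a$ and $N_b$ be the numbers of rough squares satisfying (a) and (b). If $Q$ is active and $w\in V_\tau(Q)$, then $\tau r_Q\le\delta(w)\le(1+1/\tau)r_Q$. So each point lies in a bounded number of these sets, and \eqref{ps} gives
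$$N_a\lesssim\int s^2\,dm\le4\Sigma .$$
A given square $Q'$ lies in $D_5(Q)$ for at most $100$ squares $Q$ of each size. Summing (b), we get
$$400\,N_b\le\sum_{Q'\text{ rough}}\ \sum_{\substack{Q:\ Q'\subset D_5(Q)\\ r_Q\ge r_{Q'}}}\frac{r_{Q'}}{r_Q}\le200\,N .$$
Therefore $N\le N_a+N/2$, and $N\lesssim\Sigma$. The theorem now follows from \eqref{reduce} and \eqref{count}.
\end{proof}

\section{Fingerprints}\label{secfin}

Let $h$ be an increasing homeomorphism of $\R$. For an interval $J=[x-t,x+t]$, put
$$\rho_h(J)=\rho_h(x,t):=\frac{h(x+t)-2h(x)+h(x-t)}{h(x+t)-h(x-t)}\in(-1,1).$$
The quasisymmetry condition of Beurling and Ahlfors \cite{BA} says that $\sup|\rho_h|<1$. The quantity $\B(h)$ in \eqref{defB} is the squared $L^2$ norm of $\rho_h$ for the hyperbolic area $dx\,dt/t^2$. It is unchanged by increasing affine maps on either side. Square integrability conditions of this type are known to characterize $\W$ among quasisymmetric maps; see \cite{WHS}. We show that they measure the distance.

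\begin{theorem}\label{thmB}
If $h\in\W$ fixes $\infty$, then
$$d([h],[\id])^2\asymp\B(h)+\B(h^{-1}).$$
\end{theorem}

We begin with the lower bound for $d$. Let $h_s$ be a piecewise $C^1$ path of normalized maps starting at the identity, with $\partial_sh_s=v_s\circ h_s$. Let $a_-<a_0<a_+$ be the images of $x-t,x,x+t$ under $h_s$. A direct computation gives
$$\partial_s\rho_{h_s}(x,t)=\frac2{(a_+-a_-)^2}\int_{a_-}^{a_0}\int_{a_0}^{a_+}\big(v_s'(b)-v_s'(a)\big)\,db\,da .$$
We have $4(a_0-a_-)(a_+-a_0)\le(a_+-a_-)^2$, and $b-a\le a_+-a_-$ on the domain of integration. So the Cauchy--Schwarz inequality yields
$$|\partial_s\rho_{h_s}(x,t)|^2\le\int_{a_-}^{a_0}\int_{a_0}^{a_+}\frac{|v_s'(b)-v_s'(a)|^2}{(b-a)^2}\,db\,da .$$

Fix $a<b$, and let $L$ be the length of $h_s^{-1}([a,b])$. If $a_-<a<a_0<b<a_+$, then $x\in h_s^{-1}([a,b])$ and $t>L/2$. The set of such $(x,t)$ has hyperbolic area at most $2$, whatever $h_s$ is. By Fubini's theorem and Proposition \ref{known}(2), the $L^2$ norm of $\partial_s\rho_{h_s}$ is thus at most an absolute multiple of the speed. Since $\rho_{\id}=0$, integration in $s$ gives $\B(h)\lesssim d([h],[\id])^2$. The same bound holds for $\B(h^{-1})$, because $d([h^{-1}],[\id])=d([h],[\id])$.

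For the upper bound, by Theorems \ref{thmdist} and \ref{thmPL}, it suffices to apply the following result to $h$ and to $h^{-1}$.

\begin{proposition}\label{propS}
If $h=g^{-1}\circ f\in\W$ fixes $\infty$, then $\|S_f\|^2\lesssim\B(h)$.
\end{proposition}

\begin{proof}
Write $\rho=\rho_h$, and use coordinates $\zeta=x+it$ on $\HH^+$. Let $J=[x-t,x+t]$, let $J_\pm$ be its right and left halves, and let $\alpha_\pm$ be the mean of $h$ over $J_\pm$. The Beurling--Ahlfors extension
$$G(\zeta):=\tfrac12(\alpha_++\alpha_-)+i(\alpha_+-\alpha_-)$$
is a quasiconformal diffeomorphism of $\HH^+$ with boundary values $h$ \cite{BA}. Let $\mu$ be its complex dilatation. We need estimates that do not involve $\|\mu\|_\infty$.

\smallskip
\textit{Step 1: $\int|\mu|^2t^{-2}\,dA\lesssim\B(h)$.}
For an interval $K=[a,b]$, let $e(K)=\frac12(h(a)+h(b))-\frac1{|K|}\int_Kh$. Put $A_\pm=|h(J_\pm)|$. Differentiating $G=u+iv$, we find
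$$tu_x=\tfrac12(A_++A_-),\qquad tv_t=\tfrac12(A_++A_-)+e(J_+)-e(J_-)>0,$$
$$tv_x=A_+-A_-,\qquad tu_t=\tfrac14(A_+-A_-)+\tfrac12\big(e(J_+)+e(J_-)\big).$$
It follows that
\begin{equation}\label{mu}
|\mu(\zeta)|\lesssim|\rho(J)|+\frac{|e(J_+)|+|e(J_-)|}{|h(J)|}.
\end{equation}
We also have $e(K)=\frac14\rho(K)|h(K)|+\frac12(e(K_+)+e(K_-))$. Let $\mathcal D_j(J)$ be the partition of $J$ into $2^j$ equal intervals. Iterating the last identity in \eqref{mu}, we get
$$|\mu(\zeta)|\lesssim\sum_{j\ge0}2^{-j}\sum_{K\in\mathcal D_j(J)}|\rho(K)|\frac{|h(K)|}{|h(J)|}\le\sum_{j\ge0}2^{-j}\Big(\sum_{K\in\mathcal D_j(J)}\rho(K)^2\Big)^{1/2}.$$
Each of the $2^j$ terms $\rho(K)^2$ has the form $\rho(x+ct,2^{-j}t)^2$, so its integral against $dx\,dt/t^2$ is $2^{-j}\B(h)$. Minkowski's inequality completes the step.

\smallskip
\textit{Step 2: let $M=\{|\mu|>1/2\}$, and let $O$ be its hyperbolic $1$-neighborhood. Then $O$ has hyperbolic area $\lesssim\B(h)$.}
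We claim that there is an absolute $\tau>0$ such that, for each $\zeta\in M$, the integral of $\rho^2\,dx\,dt/t^2$ over the hyperbolic disk of center $\zeta$ and radius $1/\tau$ is at least $\tau$.

If not, affine changes of variable give homeomorphisms $h_n$ with $h_n(-2)=0$, $h_n(2)=1$ and $|\mu_n(i)|>1/2$, such that $\rho_{h_n}\to0$ in $L^2_{\rm loc}$. Along a subsequence, $\rho_{h_n}\to0$ almost everywhere and $h_n$ converges pointwise on $[-2,2]$. The monotone limit satisfies the midpoint identity for almost all $[x-t,x+t]\subset(-2,2)$, so it is affine on $(-2,2)$.

The limit is not constant there. If it were a constant at most $1/2$, then $\rho_{h_n}(x,t)\to1$ whenever $-2<x-t<x<2<x+t$, and the other case is symmetric. So $h_n$ converges uniformly on $[-1,1]$ to a nonconstant affine map. By \eqref{mu}, $\mu_n(i)\to0$, a contradiction. This proves the claim.

Consequently a maximal $1$-separated subset of $M$ has $\lesssim\B(h)$ points. The hyperbolic disks of radius $2$ about these points cover $O$. Since $\B(h)<\infty$, this also shows that $O$ is relatively compact in $\HH^+$.

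\smallskip
\textit{Step 3: the estimate of $S_f$.}
We use the classical area method (compare \cite{AZ}), together with an integration by parts near $M$. Extend $f$ to a quasiconformal map $F$ of the plane by setting $F=g\circ G$ on $\HH^+$. Fix $z\in\HH^-$, put $y=|\operatorname{Im}z|$, and let
$$\Phi(\zeta):=\frac{f'(z)}{F(\zeta)-f(z)}=\frac1{\zeta-z}-\frac{P_f(z)}2-\frac{S_f(z)}6(\zeta-z)+\cdots .$$
On $\HH^+$, the map $\Phi$ is injective with dilatation $\mu$, and $|\Phi|\le2/y$ by Koebe's theorem. Its Jacobian therefore has integral at most $4\pi/y^2$ over $\HH^+$. The function $\Phi(\zeta)-1/(\zeta-z)$ is bounded, so the Cauchy--Pompeiu formula gives
$$S_f(z)=\frac6\pi\int_{\HH^+}\frac{\bar\partial\Phi(\zeta)}{(\zeta-z)^2}\,dA(\zeta).$$

Let $\chi=\max(0,1-\dist_{\rm hyp}(\cdot,M))$. Then $\chi=1$ on $M$, $\chi=0$ outside $O$, and $|\nabla\chi|\le1/t$. Split the integral by means of $1-\chi$ and $\chi$. Outside $M$, we have $|\bar\partial\Phi|^2\le\frac43|\mu|^2\operatorname{Jac}\Phi$, so the first part is bounded by the Cauchy--Schwarz inequality. In the second part we integrate by parts and use $|\Phi|\le2/y$. The result is
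$$y^2|S_f(z)|\lesssim\Big(\int_{\HH^+}\frac{y^2|\mu|^2}{|\zeta-z|^4}\,dA(\zeta)\Big)^{1/2}+\int_O\frac{yt}{|\zeta-z|^2}\,\frac{dA(\zeta)}{t^2}.$$

Now square this and integrate against $dA(z)/y^2$. Since $\int_{\HH^-}|\zeta-z|^{-4}\,dA(z)=\pi/(4t^2)$, the first term contributes $\lesssim\int|\mu|^2t^{-2}\,dA$. For the second term, note that
$$\int_{\HH^+}\frac{yt}{|\zeta-z|^2}\,t^{1/2}\,\frac{dA(\zeta)}{t^2}=\pi^2y^{1/2},$$
and that the same identity holds with the variables exchanged. By Schur's test, this kernel defines a bounded operator between the hyperbolic $L^2$ spaces. The second term thus contributes at most a constant times the hyperbolic area of $O$. Steps 1 and 2 finish the proof.
\end{proof}

This completes the proof of Theorem \ref{thmB}. Formula \eqref{main} follows on taking $h_1=k_1^{-1}$ and $h_2=k_2^{-1}$ in Theorem \ref{thmdist}.

\section{Shapes}\label{secgeo}

The \textit{Grunsky operator} of $f$ acts on the Bergman space of $\HH^-$ through the kernel
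$$l_f(z,w):=\frac1\pi\left(\frac{f'(z)f'(w)}{(f(z)-f(w))^2}-\frac1{(z-w)^2}\right).$$
For $h\in\W$, the Grunsky operators of $f$ and $g$ are Hilbert--Schmidt and have the same nonzero singular values $\kappa_n<1$. These numbers are M\"obius invariants of $\Gamma$, and
\begin{equation}\label{det}
I(h)=-12\sum_n\log(1-\kappa_n^2);
\end{equation}
see \cite{TT,WAN}. One might expect values $\kappa_n$ close to $1$ to make this sum much larger than $\sum\kappa_n^2$. This never happens.

\begin{theorem}\label{thmG}
For all $h\in\W$,
$$d([h],[\id])^2\asymp-\sum_n\log(1-\kappa_n^2)\asymp\sum_n\kappa_n^2 .$$
\end{theorem}

\begin{proof}
We have $l_f(z,z)=S_f(z)/(6\pi)$. The pointwise bound for Bergman functions, applied to $l_f(z,\cdot)$, gives
$$y^2|S_f(z)|^2\le9\pi\int_{\HH^-}|l_f(z,w)|^2\,dA(w).$$
Hence $\|S_f\|^2\le9\pi\sum\kappa_n^2$, and likewise for $g$. By Theorem \ref{thmPL} and \eqref{det},
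$$I(h)\lesssim\sum\kappa_n^2\le I(h)/12 .$$
It remains to apply Theorem \ref{thmdist}.
\end{proof}

For a shape $\Gamma$, let $K$ be the Neumann--Poincar\'e operator, whose kernel is $K(x,y)=\frac1\pi\langle y-x,n(y)\rangle/|y-x|^2$. Its nonzero eigenvalues, with multiplicity, are $1$ and the numbers $\pm\kappa_n$ \cite{SCH,KPS}. Therefore
$$\int_\Gamma\int_\Gamma K(x,y)K(y,x)\,|dx|\,|dy|=\operatorname{tr}K^2=1+2\sum_n\kappa_n^2 .$$
Up to normalization, this is the M\"obius invariant energy of planar domains studied by O'Hara and Solanes \cite{OS}. Combining the identity with Theorem \ref{thmG}, we obtain the first part of the following corollary.

\begin{corollary}
Formula \eqref{geom} holds for every shape. In particular, if $E_A$ is an ellipse with axis ratio $A\ge1$, then
$$d(E_A,\mathrm{circle})\asymp\frac{A-1}{\sqrt A}.$$
\end{corollary}

\begin{proof}
The exterior map of $E_A$ is $\phi_+(z)=z+\kappa/z$, with $\kappa=(A-1)/(A+1)$. Since $(\phi_+(z)-\phi_+(w))/(z-w)=1-\kappa/(zw)$, we have $\kappa_n=\kappa^n$ for $n\ge1$. Thus $\sum\kappa_n^2=(A-1)^2/(4A)$.
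\end{proof}

Ellipses also show why both sides of the curve must be deformed. Here $S_{\phi_+}=-6\kappa/(z^2-\kappa)^2$, whose squared norm is $O(\log A)$ as $A\to\infty$, whereas the energy is comparable to $A$. So neither term in Theorem \ref{thmPL} can be omitted.

\end{document}
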